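\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\mc}{\mathcal}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Higher-rank lattices in big mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Farb--Kaimanovich--Masur superrigidity theorem to infinite-type surfaces. For a stable surface of infinite genus with countably many planar ends, a finite graph on the grand splitting decides between two extremes: either every homomorphism from a lattice in a simple Lie group of higher rank to the mapping class group has finite image, or the mapping class group contains every countable group. We also prove superrigidity for the pure mapping class group of every infinite-type surface other than the Loch Ness monster.
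\end{abstract}

\section{Introduction}

For a surface $\Sigma$ of finite type, the action of $\MCG(\Sigma)$ on the curve graph puts strong restrictions on subgroups. A central example is the theorem of Farb, Kaimanovich and Masur that every homomorphism from a higher-rank lattice to $\MCG(\Sigma)$ has finite image \cite{FM,KM}. Bestvina and Fujiwara recovered it from the curve graph by means of bounded cohomology \cite{BF}. In this paper, a \emph{higher-rank lattice} is a lattice, cocompact or not, in a connected linear simple Lie group of real rank at least two.

Restrictions of this kind are among the main motivations for studying hyperbolic graphs of infinite-type surfaces \cite{BW}. One such graph is the grand arc graph of Bar-Natan and Verberne \cite{BV}. It is built from the \emph{grand splitting} $\mc S(\Sigma)$ of the maximal ends, and it is hyperbolic when $3\le|\mc S(\Sigma)|<\infty$. Abbott, Bar-Natan and Vadnere \cite{ABV} describe a dense subset of its boundary. They use this to obtain infinite-dimensional bounded cohomology for subgroups containing two independent loxodromics and a pseudo-Anosov on a compact witness.

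This does not exclude lattices, which never contain loxodromics \cite{Hae}. In finite type an infinite subgroup without loxodromics preserves a multicurve, but in infinite type it need not. As far as we know, apart from cases that reduce to finite type, two extremes were understood. The stabilizer of an isolated puncture acts faithfully on a circle \cite{Cal,BW}, so it contains no higher-rank lattice. On the other hand, if $\Sigma$ has no planar ends and its end space is self-similar, then $\MCG(\Sigma)$ contains every countable group \cite{APV}.

We show that the grand splitting governs the question. The \emph{sharing graph} $\mc Q(\Sigma)$ has vertex set $\mc S(\Sigma)$, and two vertices are joined if uncountably many non-planar ends lie below both of them in the Mann--Rafi order. See Section~\ref{sec:background} for definitions.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a stable surface of infinite genus with at most countably many non-maximal planar ends.
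\begin{enumerate}
\item If $\mc Q(\Sigma)$ is disconnected, every homomorphism from a higher-rank lattice to $\MCG(\Sigma)$ has finite image.
\item If $\mc Q(\Sigma)$ is connected, $\MCG(\Sigma)$ contains every countable group.
\end{enumerate}
\end{thm}

For example, the first case holds for the ladder surface and for every surface with finitely many, but at least two, ends. Superrigidity also holds in many situations without stability or infinite genus.

\begin{thm}\label{thm:rigid}
Let $\Sigma$ be an infinite-type surface and $\Gamma$ a higher-rank lattice. A homomorphism $\rho\colon\Gamma\to\MCG(\Sigma)$ has finite image in each of the following cases:
\begin{enumerate}
\item $2\le|\mc S(\Sigma)|<\infty$ and $\Sigma$ has at most countably many non-maximal ends;
\item $\Sigma$ has at most countably many ends, and has either finite positive genus or at least two maximal ends;
\item $\rho(\Gamma)$ lies in the pure mapping class group and $\Sigma$ is not the Loch Ness monster.
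\end{enumerate}
\end{thm}

The exception in the third case is necessary by \cite{APV}. For the property of containing every countable group, we obtain a classification of all stable surfaces.

\begin{thm}\label{thm:universal}
Let $\Sigma$ be a stable surface of infinite type. Then $\MCG(\Sigma)$ contains every countable group if and only if $\Sigma$ has infinite genus and $\mc Q(\Sigma)$ is connected. In that case, the embeddings can be chosen to come from free actions on $\Sigma$ by homeomorphisms.
\end{thm}

To prove superrigidity, we first use property (T) to find an invariant partition of the ends into two clopen sets. One side of the partition determines, up to finite dimension, a subspace of the homology of $\Sigma$ with coefficients in a skew field. The next theorem makes this subspace invariant. From the invariant subspace we extract an invariant finite multicurve, and hence an action of a finite-index subgroup on a circle.

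\begin{thm}[see Theorem~\ref{thm:fixed}]\label{thm:subspaces}
Let a higher-rank lattice $\Gamma$ act linearly on a vector space over a skew field. Let $V$ be a subspace with $\dim\,(V+\gamma V)/(V\cap\gamma V)<\infty$ for all $\gamma\in\Gamma$. Then there is an invariant subspace $W$ with $\dim\,(V+W)/(V\cap W)<\infty$.
\end{thm}

This is a linear analogue of results on commensurated subgroups for non-uniform lattices \cite{SW,SVW}. Our proof also covers cocompact lattices. It adapts the harmonic map method of Gromov and Schoen \cite{GS} to an increasing union of Euclidean buildings, using an energy estimate that does not depend on the dimension of the building.

\subsection{Planar ends and comparison with Aougab--Patel--Vlamis}

Aougab, Patel and Vlamis \cite{APV} realize countable groups by hyperbolic isometries, which gives Theorem~\ref{thm:main}(2) when $|\mc S(\Sigma)|=1$ and there are no planar ends. They also show that a compact non-displaceable subsurface forces every isometry group to be finite. Our actions are not properly discontinuous, and they exist even in that situation.

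For instance, let $\Sigma$ have no planar ends, and let its end space be a Cantor set together with three sequences of isolated points converging to three of its points. Then $\mc Q(\Sigma)$ is a triangle, so $\MCG(\Sigma)$ contains every countable group. This surface and the surface with exactly three ends both have $|\mc S(\Sigma)|=3$, so hyperbolicity of the grand arc graph does not decide superrigidity.

Our construction adds handles freely, so it does not apply when the shared ends are planar. Our rigidity argument does not cover uncountably many shared planar ends, nor planar surfaces with one maximal end.

\begin{question}
Does superrigidity hold for the flute surface, or for the complement of a Cantor set in a closed surface of positive genus?
\end{question}

\paragraph*{Organization of the paper.} Section~\ref{sec:background} contains background. We prove Theorem~\ref{thm:subspaces} in Section~\ref{sec:subspaces}, construct invariant multicurves in Section~\ref{sec:multicurves}, and prove Theorem~\ref{thm:rigid} in Section~\ref{sec:rigid}. Section~\ref{sec:actions} constructs actions of arbitrary countable groups, and Section~\ref{sec:classification} proves Theorems~\ref{thm:main} and~\ref{thm:universal}. We rely on two recent theorems, cited from the preprints \cite{BDM,DH}. Appendix~\ref{sec:appendix} shows how to avoid both for finite-index subgroups of $\SL_n(\Z)$.

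\section{Background}\label{sec:background}

Surfaces are connected, oriented and without boundary unless stated otherwise, and mapping classes preserve orientation.

\subsection{Ends and the grand splitting}

Let $E=E(\Sigma)$ be the space of ends. The non-planar ends form a closed subset, and a \emph{puncture} is an isolated planar end. Homeomorphisms between subsets of end spaces must respect planarity, and embeddings must have open image. Surfaces are classified by genus and end space, and every pair of a non-empty compact totally disconnected metrizable space and a closed subset occurs \cite{Ric}.

Write $x\preceq y$ if every neighbourhood of $y$ contains a copy of a neighbourhood of $x$. Maximal ends exist, and each equivalence class of maximal ends is finite or a Cantor set \cite{MR}. The \emph{grand splitting} $\mc S(\Sigma)$ consists of the Cantor classes and the individual points of the finite classes. Its elements are disjoint closed sets permuted by $\MCG(\Sigma)$.

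A clopen neighbourhood $U$ of $y$ is \emph{stable} if every clopen neighbourhood $U'\subseteq U$ of $y$ is homeomorphic to $U$ by a map fixing $y$. By \cite[Section~3]{BDR}, this agrees with the definition in \cite{MR}. We write $U^*=U\setminus\{y\}$, and note that $x\preceq y$ for all $x\in U$. A surface is \emph{stable} if every end has a stable neighbourhood. The following facts are standard.

\begin{lem}\label{lem:stable}
\begin{enumerate}
\item If $U$ is a stable neighbourhood and $Z$ is a countable disjoint union of copies of compact open subsets of $U^*$, then $U^*\sqcup Z\cong U^*$.
\item If $\Sigma$ is stable, then $\mc S(\Sigma)=\{E_1,\dots,E_n\}$ is finite, and $E=U_1\sqcup\dots\sqcup U_n$, where $U_i\supseteq E_i$ is a stable neighbourhood of a point $y_i\in E_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Each compact open subset of $U^*$ embeds in every punctured neighbourhood of $y$. So $U^*$ has a clopen subset homeomorphic to $\mathbb N\times Z$, which gives (1).

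By compactness, $E$ has a finite partition into stable neighbourhoods $U_i$ of points $y_i$. Take one with the fewest parts. By (1), $U_j$ does not embed in $U_i^*$ for $i\ne j$. Hence if $y_j\preceq z$ and $z\in U_i$ with $i\neq j$, then $z=y_i$, and an embedding $U_j\to U_i$ must send $y_j$ to $y_i$. Thus each $y_j$ is maximal. If $U_j^*$ contains an end equivalent to $y_j$, then the class of $y_j$ is infinite and lies in $U_j$. Otherwise $y_j$ is the only maximal end in $U_j$, and its class is finite. This gives (2).
\end{proof}

In this notation, $E_i$ and $E_j$ are adjacent in $\mc Q(\Sigma)$ when uncountably many non-planar ends $x$ satisfy $x\preceq y_i$ and $x\preceq y_j$.

\subsection{Lattices and circle actions}

A higher-rank lattice $\Gamma$ is finitely generated and virtually torsion-free. Its finite-index subgroups are again higher-rank lattices. We use two further facts.
\begin{itemize}
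\item[(L1)] If $\Gamma$ acts on a set and each generator changes a subset $J$ by finitely many points, then $J$ differs from an invariant subset by finitely many points. This follows from property (T); see \cite{Cor}.
\item[(L2)] Every homomorphism $\Gamma\to\mathrm{Homeo}^+(S^1)$ has finite image. Ghys \cite{Ghy} provides a finite orbit, and Deroin and Hurtado \cite{DH} rule out non-trivial orientation-preserving actions on the line.
\end{itemize}

Give an infinite-type surface $\Sigma$ a complete hyperbolic metric by gluing pairs of pants whose cuffs are cusps or geodesics of length one. Let $\pi$ be the deck group of $\mathbb H^2\to\Sigma$. It is free, and its limit set is $\partial\mathbb H^2$. A lift of a homeomorphism of $\Sigma$ induces an automorphism of $\pi$, which determines an equivariant homeomorphism of $\partial\mathbb H^2$. The next lemma is well known; compare \cite{Cal,BW}.

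\begin{lem}\label{lem:circle}
The stabilizer in $\MCG(\Sigma)$ of a puncture, or of an oriented simple closed geodesic, embeds in $\mathrm{Homeo}^+(S^1)$.
\end{lem}

\begin{proof}
Let $w\in\pi$ represent the puncture or curve, and let $I$ be a component of $\partial\mathbb H^2\setminus\mathrm{Fix}(w)$. An element of the stabilizer has a lift commuting with $w$, unique up to $\langle w\rangle$, so it acts on the circle $I/\langle w\rangle$. If it acts trivially, some lift fixes $I$ pointwise. The induced automorphism then fixes every hyperbolic element of $\pi$ whose attracting point lies in $I$. These elements generate $\pi$, so the mapping class is trivial.
\end{proof}

\section{Commensurated subspaces}\label{sec:subspaces}

\begin{defn}
Let $H$ be a vector space over a skew field. A \emph{commensurate family} is a non-empty set $\mc L$ of subspaces that is closed under finite sums and intersections, contains every subspace lying between two of its members, and satisfies
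\[
d(V,W):=\dim\,(V+W)/(V\cap W)<\infty\qquad\text{for all }V,W\in\mc L.
\]
In an \emph{action} on $\mc L$, we require the permutation given by each group element to be induced by some semilinear bijection of $H$.
\end{defn}

The function $d$ is an invariant metric. Fixing $V_0\in\mc L$, put $\rk V=\dim V/(V\cap V_0)-\dim V_0/(V\cap V_0)$.

\begin{thm}\label{thm:fixed}
Every action of a higher-rank lattice on a commensurate family has a fixed point.
\end{thm}

Theorem~\ref{thm:subspaces} is the case where $\mc L$ consists of all subspaces at finite distance from $V$. We first recall that a bounded orbit suffices. This goes back to Schlichting and Bergman--Lenstra, and the argument below is Wagner's \cite{Wag}.

\begin{lem}\label{lem:bounded}
An action on $\mc L$ with a bounded orbit $\mc O$ has a fixed point.
\end{lem}

\begin{proof}
For a finite intersection $I$ of members of $\mc O$, let $m(I)=\max_{W\in\mc O}\dim\,(I+W)/W$. Let $m$ be the least value of $m(I)$. The set $\mc I$ of those $I$ with $m(I)=m$ is closed under intersection. For $I\in\mc I$, let $N(I)\in\mc L$ be the intersection of the spaces $I+W$ over all $W\in\mc O$ with $\dim\,(I+W)/W=m$.

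Suppose $I'\subseteq I$ lie in $\mc I$ and $\dim\,(I'+W)/W=m$. Then $I'+W=I+W$. Hence $N(I')\supseteq N(I)$. The spaces $N(I)$ thus form an invariant directed family with $\rk$ bounded above. Its largest member is fixed.
\end{proof}

\subsection{The space of filtrations}

Let $V_-\subseteq V_+$ lie in $\mc L$. The decreasing $\R$-filtrations of $V_+/V_-$ form a Euclidean building, the product of a line with the cone over the spherical building of $V_+/V_-$. A basis $e_1,\dots,e_N$ gives an apartment $\R^N$, in which the point $(a_i)$ is the filtration $t\mapsto\mathrm{span}\{e_i:a_i\ge t\}$. The union of the cubes $[0,1]^N$ is closed and convex, so it is a complete CAT(0) space. We call it a \emph{piece}.

Regard a point of this piece as a family $(V_t)_{0<t\le1}$ of subspaces between $V_-$ and $V_+$. Shrinking $V_-$ and enlarging $V_+$ gives an isometric inclusion of pieces, because a basis adapted to two filtrations extends by vectors that have the same weight in both. Let $Y$ be the union of all pieces; this is the orthoscheme complex of $\mc L$, as in \cite{CCHO}. Finitely many pieces always lie in a common piece.

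An action on $\mc L$ induces an isometric action on $Y$. Constant filtrations embed $\mc L$ in $Y$, with
\begin{equation}\label{eq:sqrt}
d_Y(V,W)^2=d(V,W).
\end{equation}

\subsection{A local energy estimate}

Let $\mathbf G$ be a connected linear simple Lie group of real rank at least two, with symmetric space $(M,\mathsf g)$ and curvature tensor $R$. Let $B$ be the unit ball about a point $o\in M$. We use the following results.
\begin{itemize}
\item[(H1)] A finite-energy map $f$ from $B$ to a complete CAT(0) space has an integrable pullback tensor $\theta_f$. The metric derivative of $f$ along $\xi$ is $|f_*\xi|=\theta_f(\xi,\xi)^{1/2}$, and the energy is $\mc E_B(f)=\int_B\tr\theta_f$. There is a unique map of least energy with the same boundary values, the \emph{harmonic replacement} of $f$, and it is locally Lipschitz \cite{KS}.
\item[(H2)] Let $u$ be an energy-minimizing map from $B$ to a Euclidean building. Outside a closed set $S$ of Hausdorff codimension at least two, $u$ is locally a harmonic map into an apartment. For each compact ball $B'\subset B$ there are Lipschitz functions $0\le\psi_k\le1$ that vanish near $S\cap B'$, tend to $1$ on $B'\setminus S$, and satisfy $\int_{B'}|\nabla du|\,|d\psi_k|\to0$. This is \cite[Theorem~6.4]{GS} for locally finite buildings, and is due to Breiner, Dees and Mese \cite{BDM} in general.
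\item[(H3)] There is a parallel tensor $Q$ on $M$, with the symmetries of a curvature tensor, such that $\langle Q,R\rangle=0$ and the form $h\mapsto Q^{ijkl}h_{jk}h_{il}$ is positive definite on traceless symmetric $2$-tensors \cite{MSY}; see also \cite{JY}.
\end{itemize}

The tensor $T$ in the next lemma depends only on $M$, and not on the piece.

\begin{lem}\label{lem:local}
There is a bounded symmetric $2$-tensor field $T$ on $B$ with $\int_B\tr T>0$ and the following property. If $f$ is a finite-energy map from $B$ to a piece and $u$ is its harmonic replacement, then
\[
\int_B\langle T,\theta_f\rangle\le\mc E_B(f)-\mc E_B(u).
\]
\end{lem}

\begin{proof}
Let $v$ be a harmonic function on an open subset of $M$. Since $Q$ is antisymmetric in its last two indices,
\[
\nabla_i\nabla_k(Q^{ijkl}v_jv_l)=Q^{ijkl}v_{jk}v_{il}+Q^{ijkl}(\nabla_i\nabla_jv_k)v_l .
\]
By antisymmetry in $i,j$, the last term is a parallel quadratic form in $dv$ whose trace is a multiple of $\langle Q,R\rangle$. It vanishes because $M$ is irreducible. So by (H3), the left side is at least a positive multiple of $|\nabla dv|^2$. We also have Bochner's formula $\frac12\Delta|dv|^2=|\nabla dv|^2-\lambda|dv|^2$, where $\lambda>0$ is the negative of the Einstein constant. Subtracting $\lambda^{-1}$ times this from a large multiple of the first identity gives a parallel endomorphism $P$ of symmetric $2$-tensors with
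\[
\dv\dv P(dv\otimes dv)\ge|dv|^2+|\nabla dv|^2 .
\]

Projection onto a piece does not increase energy, so (H2) applies to $u$. On $B\setminus S$, put $Z=\dv P\theta_u$. Summing over the coordinates of an apartment gives
\[
\dv Z\ge|du|^2+|\nabla du|^2,\qquad |Z|\le C|du|\,|\nabla du|.
\]
Here and below, constants depend only on $M$ and the test function. Let $\eta=\zeta^2$ with $\zeta\in C_c^\infty(B)$. Integrate against $\eta\psi_k$. By (H2) and the local bound on $|du|$,
\[
\int\eta\psi_k\left(|du|^2+|\nabla du|^2\right)\le-\int\psi_k\langle d\eta,Z\rangle+o(1).
\]
The integral on the right is at most $\frac12\int\eta\psi_k|\nabla du|^2+C\int|d\zeta|^2|du|^2$. Hence $|\nabla du|\in L^2_{\rm loc}(B)$. Since $S$ is closed and has zero measure in codimension one, it follows that $\theta_u\in W^{1,1}_{\rm loc}(B)$. Letting $k\to\infty$ and integrating by parts again, we obtain $\int\eta|du|^2\le\int\langle\nabla^2\eta,P\theta_u\rangle$.

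Now fix $\eta\ne0$ and put $T_0=\eta\,\mathsf g-P^*\nabla^2\eta$. The trace of $P^*\nabla^2\eta$ is a divergence, so
\begin{equation}\label{eq:T0}
\int_B\langle T_0,\theta_u\rangle\le0,\qquad\int_B\tr T_0=\int_B\eta>0 .
\end{equation}

It remains to compare $\theta_f$ with $\theta_u$. Put $\delta=\mc E_B(f)-\mc E_B(u)$, and let $w$ be the pointwise midpoint of $f$ and $u$. Convexity of the metric gives $|w_*\xi|\le\frac12(|f_*\xi|+|u_*\xi|)$, so
\[
|w_*\xi|^2\le\tfrac12|f_*\xi|^2+\tfrac12|u_*\xi|^2-\tfrac14\left(|f_*\xi|-|u_*\xi|\right)^2 .
\]
Integrate over the unit tangent bundle of $B$. Since $\mc E_B(w)\ge\mc E_B(u)$, the integral of $(|f_*\xi|-|u_*\xi|)^2$ is at most $C\delta$. By Cauchy--Schwarz, $\int_B|\theta_f-\theta_u|\le C(\delta\,\mc E_B(f))^{1/2}$. Together with \eqref{eq:T0}, this gives a constant $C_1>0$ with
\[
\int_B\langle T_0,\theta_f\rangle\le\varepsilon\,\mc E_B(f)+C_1\delta/\varepsilon\qquad\text{for all }\varepsilon>0.
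\]
Take $T=(\varepsilon/C_1)(T_0-\varepsilon\mathsf g)$ with $\varepsilon$ small.
\end{proof}

\subsection{Bounded orbits}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
By Lemma~\ref{lem:bounded} and \eqref{eq:sqrt}, it suffices to show that the lattice $\Gamma<\mathbf G$ has a bounded orbit in $Y$. For this we may assume that $\Gamma$ is torsion-free. Call $f\colon M\to Y$ \emph{admissible} if it is $\Gamma$-equivariant, maps each ball into a piece with finite energy, and has finite total energy $\mc E(f)=\int_{\Gamma\backslash M}\tr\theta_f$. We use barycenters of finitely supported probability measures on $Y$. The barycenter map is $1$-Lipschitz for the $L^1$ transport distance \cite{Stu}.

\begin{claim}
There is an admissible map $f_0$ that is locally Lipschitz.
\end{claim}

Let $\Omega$ be the Dirichlet domain centred at $o$, and let $r(x)=d(x,\Gamma o)$. Convolve the indicator functions of the sets $\gamma\Omega$ with a smooth radial probability density supported in the unit ball. This gives a locally finite equivariant partition of unity $(p_\gamma)$ with $\sum_\gamma|dp_\gamma|$ bounded. Let $f_0(x)$ be the barycenter of the points $\gamma V_0$ with weights $p_\gamma(x)$.

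The elements $\gamma$ that contribute near $x$ satisfy $d(x,\gamma o)\le r(x)+3$. The orbit map $\Gamma\to M$ is a quasi-isometric embedding \cite{LMR}, so these elements lie within word distance $C(1+r(x))$ of one another. Hence the local Lipschitz constant of $f_0$ at $x$ is at most $C'(1+r(x))$. The function $r$ is square-integrable on $\Gamma\backslash M$ \cite[Section~2]{Sha}, which proves the claim.

\begin{claim}
There are $c,C>0$ such that for every admissible $f$ there is an admissible $f'$ with
\[
\mc E(f')\le(1-c)\,\mc E(f),\qquad\int_{\Gamma\backslash M}d_Y(f,f')^2\le C\,\mc E(f).
\]
\end{claim}

We may assume $\mc E(f)>0$. Normalize Haar measure on $\mathbf G$ to project to the volume of $M$, and put $\tau(g)=\int_B\langle T,\theta_{f\circ g}\rangle$. The tensor $\int_{\Gamma\backslash\mathbf G}g^*\theta_f\,dg$ is $\mathbf G$-invariant and has trace $\mc E(f)$, so it equals $\mc E(f)\,\mathsf g/\dim M$. Therefore
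\[
\int_{\Gamma\backslash\mathbf G}\tau=\kappa\,\mc E(f),\qquad\text{where }\kappa=\frac1{\dim M}\int_B\tr T>0 .
\]
In a fundamental domain for $\Gamma$ in $\mathbf G$, choose disjoint Borel sets $\Omega_1,\dots,\Omega_N$ of positive measure such that each $\Omega_io$ has diameter at most $1$ and $\sum_i\int_{\Omega_i}\tau\ge\kappa\,\mc E(f)/2$. Choose $g_i\in\Omega_i$ at which $\tau$ is at least its mean on $\Omega_i$. Let $m$ be the volume of a ball of radius $3$, and put $q_i=\mathrm{vol}(\Omega_i)/m$.

Let $u_{\gamma,i}$ be the harmonic replacement of $f$ on $\gamma g_iB$, extended by $f$ outside this ball. If $\gamma g_iB$ meets $B(x,1)$, then $\gamma\Omega_io\subseteq B(x,3)$. So the finitely many such pairs $(\gamma,i)$ have total weight $\sum q_i\le1$. On $B(x,1)$, let $f'$ be the barycenter of these maps $u_{\gamma,i}$ with weights $q_i$, together with $f$ with the remaining weight. The definitions agree on overlaps. The map $f'$ is equivariant and sends each ball into a piece. By the Lipschitz property of barycenters,
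\[
\tr\theta_{f'}\le\tr\theta_f+\sum_{\gamma,i}q_i\left(\tr\theta_{u_{\gamma,i}}-\tr\theta_f\right),\qquad
d_Y(f,f')^2\le\sum_{\gamma,i}q_i\,d_Y(f,u_{\gamma,i})^2 .
\]
Integrate both inequalities over $\Gamma\backslash M$. With Lemma~\ref{lem:local}, the first gives
\[
\mc E(f')\le\mc E(f)-\sum_iq_i\tau(g_i)\le\left(1-\frac{\kappa}{2m}\right)\mc E(f).
\]
The function $d_Y(f,u_{\gamma,i})$ has zero boundary values on $\gamma g_iB$. By the Poincar\'e inequality, the second gives $\int d_Y(f,f')^2\le C\sum_iq_i\,\mc E_{g_iB}(f)\le C\,\mc E(f)$. This proves the claim.

Iterating from $f_0$ gives admissible maps $f_k$ whose energies decay geometrically. The norms of $d_Y(f_0,f_k)$ in $L^2(\Gamma\backslash M)$ are therefore bounded by a constant $C_0$. Let $B_0$ be a ball that embeds in $\Gamma\backslash M$, and fix $\gamma\in\Gamma$. The Poincar\'e inequality on a ball containing $B_0\cup\gamma B_0$, whose constant does not depend on the target, shows that
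\[
\int_{B_0}d_Y(f_k(x),\gamma f_k(x))^2\,dx=\int_{B_0}d_Y(f_k(x),f_k(\gamma x))^2\,dx\longrightarrow0 .
\]
Hence $\|d_Y(f_0,\gamma f_0)\|_{L^2(B_0)}\le2C_0$ for every $\gamma$. Since $f_0(B_0)$ is bounded, so are the orbits of $\Gamma$.
\end{proof}

\section{Invariant multicurves}\label{sec:multicurves}

Throughout this section, $\Sigma$ has infinite type, and $A\subset E$ is a clopen set such that both $A$ and $E\setminus A$ contain an end that is not a puncture.

\subsection{Homology with coefficients in a skew field}

Choose a bi-invariant order on the free group $\pi$. The formal series $\sum a_ww$ with rational coefficients and well-ordered support form the Malcev--Neumann skew field. Let $\mc D$ be the skew subfield generated by $\Q\pi$. Lewin \cite{Lew} proved that $\mc D$ is the universal field of fractions of $\Q\pi$. In particular, every automorphism of $\pi$ extends uniquely to $\mc D$.

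Let $H=H_1(\Sigma;\mc D)$, computed from the chain complex $\mc D\otimes_{\Q\pi}C_*(\mathbb H^2;\Q)$. A lift $\tilde f$ of a homeomorphism induces an automorphism $\varphi$ of $\pi$, and acts semilinearly on $H$ by $a\otimes\sigma\mapsto\varphi(a)\otimes\tilde f\sigma$. A deck transformation $w$ acts as multiplication by the scalar $w$. Therefore $\MCG(\Sigma)$ acts on the set of subspaces of $H$.

Let $\mc U$ be the set of possibly disconnected subsurfaces $U$, closed in $\Sigma$ and with compact boundary, whose set of ends differs from $A$ by finitely many punctures. Let $V(U)$ be the image of $H_1(U;\mc D)$ in $H$, and put
\[
\mc L_A=\{V: V(U)\subseteq V\subseteq V(U')\text{ for some }U,U'\in\mc U\}.
\]

Let $W$ be a connected finite union of pairs of pants, so large that each complementary component has infinite type and has either all or none of its ends in $A$. Let $U_-$ be the closure of the union of the components with ends in $A$, and let $U_+=U_-\cup W$. Both lie in $\mc U$, and $\emptyset\ne U_-\subset U_+\ne\Sigma$. Any finitely many members of $\mc U$ lie between $U_-$ and $U_+$ once $W$ is large enough. By excision, $V(U_+)/V(U_-)$ is finite-dimensional. Thus $\mc L_A$ is a commensurate family, and the stabilizer of $A$ in $\MCG(\Sigma)$ acts on it.

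Fix $\tilde o\in\mathbb H^2$, and let $[u]$ be a path from $\tilde o$ to $u\tilde o$. For non-commuting $u,v\in\pi$, the chain
\[
z(u,v)=(u-1)^{-1}[u]-(v-1)^{-1}[v]
\]
is a cycle. Moving $\tilde o$ along a path $\sigma$ changes each of the two terms by $\sigma$, up to boundaries. So the class $z(u,v)\in H$ does not depend on $\tilde o$, and $\tilde f_*z(u,v)=z(\varphi u,\varphi v)$. These classes detect subsurfaces. A related use of skew fields to detect subgroups of free groups appears in \cite{Jai}.

\begin{lem}\label{lem:detect}
If $z(u,v)\in V(U_+)$, then $u$ is conjugate into $\pi_1(U_+)$.
\end{lem}

\begin{proof}
No component of $\Sigma\setminus U_+$ has compact closure, so $\pi_1(U_+)$ is a free factor of $\pi$. Replace the pair $(\Sigma,U_+)$ by a rose and a subrose. Let $x$ be a petal outside the subrose, and let $\partial u\in\Q\pi$ be the coefficient of a fixed lift of $x$ in $[u]$. The hypothesis says that
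\[
\xi:=(u-1)^{-1}\partial u=(v-1)^{-1}\partial v .
\]
The series $(u-1)^{-1}$ is supported on $\langle u\rangle$. So the support of $\xi$ lies in finitely many cosets $\langle u\rangle w$, and likewise in finitely many cosets $\langle v\rangle w'$. Since $\langle u\rangle\cap\langle v\rangle=1$, the support is finite.

It follows that the coefficients of $\partial u=(u-1)\xi$ sum to zero on every coset $\langle u\rangle w$. In the cover of the rose corresponding to $\langle u\rangle$, these sums are the coefficients of the lifts of $x$ in the cycle defined by $[u]$. That cycle is the embedded core circle of the cover. Hence $x$ does not occur in the cyclic reduction of $u$.
\end{proof}

\subsection{From subspaces to curves}

A \emph{region} is a union of components of the complement in $\Sigma$ of finitely many disjoint simple closed geodesics. The mapping class group acts on regions and on closed geodesics by straightening. This action preserves inclusion of regions, and containment of a self-crossing closed geodesic in a region.

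\begin{lem}\label{lem:regions}
For regions $R$ and $R'$, there is a region $R''\subseteq R\cap R'$ containing every self-crossing closed geodesic in $R\cap R'$.
\end{lem}

\begin{proof}
The set $R\cap R'$ has finitely many components, and the metric completion of each has compact, locally convex, piecewise geodesic boundary. Components with abelian fundamental group contain no self-crossing closed geodesic. In every other component, each boundary circle is parallel to a simple closed geodesic, and these geodesics bound the convex core. Let $R''$ be the union of the interiors of these cores.
\end{proof}

\begin{prop}\label{prop:multicurve}
Suppose $\Lambda<\MCG(\Sigma)$ preserves $A$ and fixes some $V\in\mc L_A$. Then $\Lambda$ preserves a non-empty finite set of disjoint simple closed geodesics.
\end{prop}

\begin{proof}
Choose $W$ with $V(U_-)\subseteq V\subseteq V(U_+)$. Let $\mc C$ be the set of self-crossing closed geodesics represented by some $u\in\pi$ such that $z(u,v)\in V$ for some $v$ not commuting with $u$. This set is $\Lambda$-invariant. It contains every self-crossing closed geodesic in $U_-$, as one sees by placing the base point in the same component of $U_-$. By Lemma~\ref{lem:detect}, all its members lie in $\mathrm{int}\,U_+$.

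Consider the regions $R\subseteq\mathrm{int}\,U_+$ that contain every member of $\mc C$. A simple closed geodesic meeting $\mathrm{int}\,U_-$ crosses a filling closed geodesic of some finite union of pants in $U_-$. So the frontier of $R$ lies in $W$. The frontier curves of nested regions do not cross, and $W$ has finite type, so every descending chain of such regions stabilizes. Let $R_0$ be a minimal one.

By Lemma~\ref{lem:regions}, $R_0$ lies in every region containing all members of $\mc C$. Hence it is $\Lambda$-invariant. It is neither empty nor all of $\Sigma$, so its frontier is the required set of curves.
\end{proof}

\section{Superrigidity}\label{sec:rigid}

\begin{thm}\label{thm:criterion}
Let $\rho\colon\Gamma\to\MCG(\Sigma)$ be a homomorphism, where $\Gamma$ is a higher-rank lattice and $\Sigma$ has infinite type. Suppose there is a clopen set $A\subset E$ such that $A\triangle\gamma A$ is countable for every $\gamma\in\Gamma$, and
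\[
\bigcap_{\gamma}\gamma A\ne\emptyset,\qquad\bigcup_\gamma\gamma A\ne E .
\]
Then $\rho$ has finite image.
\end{thm}

\begin{proof}
We first make $A$ invariant. The set $O=\bigcup_\gamma(A\triangle\gamma A)=\bigcup_\gamma\gamma A\setminus\bigcap_\gamma\gamma A$ is open, invariant and countable. Its Cantor--Bendixson derivatives $O^{(\alpha)}$ are therefore eventually empty. Let $\alpha$ be the least ordinal for which there is a clopen set $A'$ with $A'\triangle A\subseteq O$ and $A'\cap O^{(\alpha)}$ invariant.

Let $\Delta$ be the union of the sets $A'\triangle sA'$ over a finite generating set. It is a compact subset of $O$ that misses $O^{(\alpha)}$, so $\alpha$ is not a limit ordinal. Suppose $\alpha=\beta+1$. Then $\Delta\cap O^{(\beta)}$ is a finite subset of the invariant set $J=O^{(\beta)}\setminus O^{(\alpha)}$. By (L1), there is a finite set $F\subseteq J$ such that $(A'\cap J)\triangle F$ is invariant. The points of $F$ are isolated in $O^{(\beta)}$, so there is a compact open set $N\subseteq O$ with $N\cap O^{(\beta)}=F$. Then $(A'\triangle N)\cap O^{(\beta)}$ is invariant, contradicting the choice of $\alpha$. Hence $\alpha=0$, and $A'$ is invariant. It agrees with $A$ outside $O$, so it is neither empty nor all of $E$.

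If $A'$ or its complement consists of punctures, then that set is finite, and a finite-index subgroup of $\Gamma$ fixes a puncture. Otherwise $\Gamma$ fixes a member of $\mc L_{A'}$ by Theorem~\ref{thm:fixed}, and by Proposition~\ref{prop:multicurve} a finite-index subgroup fixes an oriented simple closed geodesic. In both cases, Lemma~\ref{lem:circle} and (L2) show that $\rho$ has finite image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We may pass to finite-index subgroups of $\Gamma$, and we apply Theorem~\ref{thm:criterion}. In case (1), assume that $\Gamma$ preserves each element of $\mc S(\Sigma)$. Let $A$ be a clopen set containing one of them and missing the others. Then $A\triangle\gamma A$ consists of non-maximal ends, so it is countable. In case (3), $\Sigma$ has at least two ends, and any non-empty proper clopen set will do.

In case (2), every maximal end has a finite orbit. If there are at least two, assume that $\Gamma$ fixes two of them, and let $A$ separate them. If $\Sigma$ has finite positive genus, write $\Sigma=S\setminus E$ with $S$ closed, and assume that $\Gamma$ fixes an end $p$. Let $\hat\Sigma$ be the preimage of $\Sigma$ in the mod $2$ homology cover of $S$. Taking the lift that fixes a chosen preimage of $p$ gives a homomorphism from the stabilizer of $p$ to $\MCG(\hat\Sigma)$. It is injective, because an automorphism of a free group is determined by its restriction to a finite-index subgroup. A finite-index subgroup of $\Gamma$ fixes two preimages of $p$, and $\hat\Sigma$ has countably many ends, so the previous argument applies.
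\end{proof}

\section{Actions of arbitrary countable groups}\label{sec:actions}

Let $G$ be a countably infinite group with identity $e$. Let $\mc T$ be a tree on the vertices $1,\dots,n$; if $n=1$, we give it a single loop. For an edge $\epsilon=\{i,j\}$, put $X_\epsilon=\{i,j\}^G$, and let
\[
X=\bigcup_\epsilon X_\epsilon\subseteq\{1,\dots,n\}^G,\qquad (gx)(h)=x(g^{-1}h).
\]
Write $\bar\imath$ for the constant configuration with value $i$. Let $D\subseteq X$ be the countable dense set of configurations that are constant outside a finite set. We assign to each $x\in D$ a countable, possibly empty, list of end spaces, depending only on the orbit of $x$.

\begin{prop}\label{prop:plumbing}
There is a surface $\Sigma'$ with a free orientation-preserving action of $G$ such that $G\to\MCG(\Sigma')$ is injective and $E(\Sigma')=X\sqcup\bigsqcup_\beta Z_\beta$, where the following hold.
\begin{enumerate}
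\item Each $Z_\beta$ is clopen and is assigned a \emph{base point} $x_\beta\in D$. Those with base point $x$ consist of infinitely many copies of each space in the list of $x$.
\item Let $r\colon E(\Sigma')\to X$ be the retraction sending $Z_\beta$ to $x_\beta$. Each $x\in X$ is a non-planar end. It has a neighbourhood basis consisting of the sets $r^{-1}(P)$ with finitely many $Z_\beta$ removed, where $P$ is a clopen neighbourhood of $x$ in $X$.
\end{enumerate}
\end{prop}

We plumb annuli as in the Thurston--Veech construction, except that each annulus crosses infinitely many others. The core of the annulus indexed by $g$ will separate the ends according to their $g$-coordinate. Until Section~\ref{sec:tubes} we treat one edge, with alphabet $\{0,1\}$. We write $x^h$ for $x$ with its $h$-coordinate changed.

\subsection{A cyclic order}

Exhaust $G$ by finite symmetric sets $\{e\}=F_0\subsetneq F_1\subsetneq\cdots$. For $h\in F_k\setminus F_{k-1}$, let $X_h$ be the finite set of configurations that vanish outside $F_k\cup hF_k$. Then
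\begin{equation}\label{eq:sym}
X_{h^{-1}}=h^{-1}X_h .
\end{equation}
A \emph{crossing mark} is a pair $(x,h)$ with $h\ne e$, $x\in X_h$ and $x(e)=0$; it starts at $x$ and finishes at $x^h$. An \emph{idle mark} is a configuration $x$ that is constant outside a finite set and has $x(e)=0$; it starts and finishes at $x$. Enumerate the idle marks. Let $\mc M_k$ consist of the first $k$ of them and the crossing marks with $h\in F_k$.

\begin{lem}\label{lem:euler}
There is a cyclic order on the set of marks such that, for every $k\geq1$, the finish of each mark in $\mc M_k$ agrees on $F_k$ with the start of the next mark in $\mc M_k$.
\end{lem}

\begin{proof}
Restricting configurations to $F_k$ makes $\mc M_k$ the edge set of a finite directed graph on $\{x\in\{0,1\}^{F_k}:x(e)=0\}$. Crossing marks come in opposite pairs, so in-degrees equal out-degrees. The graph is connected by induction, since marks with $h\in F_k\setminus F_{k-1}$ connect any two vertices that agree on $F_{k-1}$. So it has an Euler circuit. Deleting the marks outside $\mc M_{k-1}$ turns an Euler circuit for $k$ into one for $k-1$. By K\"onig's lemma, there is a compatible sequence of Euler circuits.
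\end{proof}

\subsection{Plumbing annuli}

Choose pairwise disjoint closed intervals $I_\mu\subset S^1$, one for each mark $\mu$, in this cyclic order. In the open annulus $\A=S^1\times(-1,1)$, give each rectangle $\mathrm{int}\,I_\mu\times(-1,1)$ oriented coordinates $(s,t)\in(-1,1)^2$, where $t$ is the second coordinate of $\A$. We divide these rectangles into open \emph{cells} with \emph{labels}.
\begin{itemize}
\item For a crossing mark $(x,h)$, the cells are the four quadrants. Their labels are $x$, $x^h$, $(x^h)^e$, $x^e$, counterclockwise from the quadrant $s,t<0$.
\item For an idle mark $x$, the cells are the halves $t<0$ and $t>0$, with labels $x$ and $x^e$.
\end{itemize}
Let $\A_g=\{g\}\times\A$, with all labels translated by $g$.

Let $g\ne g'$. By \eqref{eq:sym}, $gX_{g^{-1}g'}=g'X_{g'^{-1}g}$. This set is a disjoint union of \emph{squares}, each consisting of four configurations that agree outside $\{g,g'\}$. Each square has two cyclic orientations. Each oriented square is read counterclockwise in exactly one rectangle of $\A_g$ and in exactly one rectangle of $\A_{g'}$. Glue these two rectangles by the quarter turn that matches their labels.

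Call the quotient of $\bigsqcup_g\A_g$ a \emph{block}. Each of its points lies in at most two annuli. A quarter turn sends the vertical sides of a rectangle to the missing boundary of the other annulus, so each gluing map has closed graph in $\A_g\times\A_{g'}$. Only finitely many rectangles are glued for each pair $g,g'$. Hence the block is a Hausdorff, connected, oriented surface.

The group $G$ acts on the block, and the labels are equivariant. A non-trivial element preserving a rectangle would exchange the two annuli containing it. It would then have order two and act as a quarter turn, which is impossible. So $G$ acts freely on cells and on points.

Let $c_g$ be the core circle of $\A_g$. There is a locally constant function $\sigma_g$ on the complement of $c_g$ that equals the $g$-coordinate of the label on every cell. On $\A_g$, it is given by the sign of $t$. In any other annulus, $c_g$ consists of finitely many vertical midlines, and by Lemma~\ref{lem:euler} the cells between consecutive midlines all have the same $g$-coordinate. These definitions agree on overlaps.

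\subsection{Tubes and ends}\label{sec:tubes}

\begin{proof}[Proof of Proposition~\ref{prop:plumbing}]
Let $\Sigma_0$ be the disjoint union of one block for each edge $\{i,j\}$ of $\mc T$, with the letters $0,1$ renamed $i,j$. Put $t_k=k/(k+1)$, and let $K_k$ be the union, over all blocks and all $g\in F_k$, of the sets $\{|t|\le t_k\}\subset\A_g$. These compact sets exhaust $\Sigma_0$.

Choose representatives $Q_1,Q_2,\dots$ for the orbits of cells. For each $a,b\ge1$, choose a closed disk in $Q_b\cap\{t_{a+b}<|s|,|t|<t_{a+b+1}\}$, and take all its translates. Each of these disjoint disks lies in the interior of $K_k$ or misses $K_k$. An annulus contains at most two cells from each orbit, so only finitely many disks lie in $K_k$.

Remove the interiors of the disks, and use the resulting boundary circles as follows.
\begin{itemize}
\item For every ordered pair of cells with the same label, including a cell paired with itself, attach infinitely many tubes joining them.
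\item For every cell, and every end space in the list of its label, attach infinitely many one-holed surfaces with that end space. Call these \emph{decorations}.
\end{itemize}
This can be done equivariantly and compatibly with orientations, since $G$ acts freely on cells. The result $\Sigma'$ is a surface with a free action of $G$. It is connected, because blocks whose edges share the vertex $i$ both have cells labelled $\bar\imath$. The group $G$ permutes the tubes freely. The core curves of two distinct tubes have connected complement, so they are not isotopic. Hence $G\to\MCG(\Sigma')$ is injective.

For $k\ge1$, let $L_k$ be the compact set formed by what remains of $K_k$ and the tubes attached to it. Let $P\subseteq X$ be a non-empty set defined by prescribing the coordinates in $F_k$. Let $N(P)\subseteq\Sigma'\setminus L_k$ consist of the points of $\Sigma_0\setminus K_k$ where $(\sigma_g)_{g\in F_k}$ takes the prescribed values, together with the tubes and decorations attached only there. Tubes join equal labels. So $\Sigma'\setminus L_k$ is the disjoint union of the open sets $N(P)$ and the interiors of the finitely many decorations attached to $K_k$.

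We claim that $N(P)$ is connected. For each cell $Q$, the set $Q\setminus K_k$ is a non-empty rectangle. The tubes place all such sets with a given label $x$ in one component $N_x$ of $\Sigma'\setminus L_k$. Every component of $\A_g\setminus K_k$ meets a cell of a crossing rectangle, and within one block the labels of such cells differ in finitely many coordinates. If two labels $x,x'$ in a block differ only at some $g\notin F_k$, then they label the two halves of an idle rectangle in $\A_g$. This rectangle misses $K_k$, so $N_x=N_{x'}$. Thus the part of $N(P)$ in each block lies in one component. Finally, if $N(P)$ meets several blocks, then $P$ prescribes a constant value $i$, and each of these parts meets $N_{\bar\imath}$. This proves the claim.

Each compact subset of $\Sigma'$ misses all the sets $N(P)$ once $k$ is large. So every $x\in X$ determines one end, by the nested sets $N(P)$ with $x\in P$, and every other end belongs to a decoration. Let the $Z_\beta$ be the end spaces of the decorations, with the label of the attaching cell as base point. The sets $N(P)$ give the neighbourhood bases in (2). They have infinite genus because of the tubes from a cell to itself.
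\end{proof}

\section{The sharing graph and the classification}\label{sec:classification}

Let $\Sigma$ be stable, and use the notation of Lemma~\ref{lem:stable}.

\begin{lem}\label{lem:cantor}
If $E_i$ and $E_j$ are adjacent in $\mc Q(\Sigma)$, there is a clopen set $Z\subseteq E$ that embeds in both $U_i^*$ and $U_j^*$ and has the following form. It is the disjoint union of a Cantor set $P'$ of non-planar ends and a sequence of clopen copies of $Z$, whose diameters tend to zero and whose accumulation set is $P'$.
\end{lem}

\begin{proof}
There are only countably many clopen sets. So two distinct non-planar ends $y,y'$ lying below both $y_i$ and $y_j$ have a common stable neighbourhood $Z$. A small neighbourhood of $y'$ is a copy of $Z$ in $Z\setminus\{y\}$. By Lemma~\ref{lem:stable}(1), $Z\sqcup Z'\cong Z$ for every clopen $Z'\subseteq Z$. Since $Z\cong Z\sqcup Z$ embeds in $U_i$, the set $Z$ embeds in $U_i^*$, and similarly in $U_j^*$.

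The points of $Z$ with a neighbourhood homeomorphic to $(Z,y)$ as a pointed space form a set without isolated points. Its closure $C$ is a Cantor set of non-planar ends. A clopen subset of $Z$ meeting $C$ contains a copy of $Z$, so it is homeomorphic to $Z$.

Let $P'$ be a nowhere dense Cantor subset of $C$. Choose successively finer clopen partitions $\mc P_0=\{Z\},\mc P_1,\dots$ with mesh tending to zero, such that every $W\in\mc P_k$ meeting $P'$ contains a member of $\mc P_{k+1}$ that meets $C$ and misses $P'$. For each such $W$, take the union of the members of $\mc P_{k+1}$ in $W$ that miss $P'$. These unions are the required copies of $Z$.
\end{proof}

\begin{prop}\label{prop:universal}
If $\Sigma$ has infinite genus and $\mc Q(\Sigma)$ is connected, then every countable group $G$ acts freely on $\Sigma$ in such a way that $G\to\MCG(\Sigma)$ is injective.
\end{prop}

\begin{proof}
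We may enlarge $G$ to be infinite. The hypotheses imply that every $y_i$ is non-planar. Let $\mc T$ be a spanning tree of $\mc Q(\Sigma)$. If $n\ge2$, choose $Z_\epsilon$ as in Lemma~\ref{lem:cantor} for each edge $\epsilon$, and let the list of a non-constant $x\in D\cap X_\epsilon$ consist of $Z_\epsilon$ alone. Let the list of $\bar\imath$ consist of the parts of a partition of $U_i^*$ into compact open sets. We show that the surface $\Sigma'$ of Proposition~\ref{prop:plumbing} is homeomorphic to $\Sigma$.

Let $P\subset X_\epsilon$ be a non-empty clopen set containing no constant configuration. We claim that $r^{-1}(P)\cong Z_\epsilon$. Each of the two spaces is a Cantor set of non-planar ends together with a sequence of clopen copies of $Z_\epsilon$. Identify the Cantor sets $P$ and $P'$, and give each copy inside $Z_\epsilon$ a nearest point of $P'$ as its base point. On both sides, every non-empty open subset of the Cantor set contains the base points of infinitely many copies. Working alternately on the two sides, at step $k$ match the first unmatched copy with an unmatched copy on the other side whose base point is within $1/k$. On both sides, points in distinct copies converge exactly when their base points do, and to the same limit. So the matching gives a homeomorphism.

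Now put $U_i'=r^{-1}\{x:x(e)=i\}$. These clopen sets partition $E(\Sigma')$. The space $U_i'\setminus\{\bar\imath\}$ is the disjoint union of the $Z_\beta$ with base point $\bar\imath$ and countably many sets $r^{-1}(P)\cong Z_\epsilon$ with $i\in\epsilon$. The former include a partition of $U_i^*$, and all these sets embed in $U_i^*$. By Lemma~\ref{lem:stable}(1), $U_i'\setminus\{\bar\imath\}\cong U_i^*$. Both $\bar\imath$ and $y_i$ are non-planar, so $U_i'\cong U_i$. Therefore $E(\Sigma')\cong E(\Sigma)$. Both surfaces have infinite genus, so they are homeomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (2) is Proposition~\ref{prop:universal}. For (1), let $A$ be the union of the $U_i$ over one component of $\mc Q(\Sigma)$. Let $\MCG_0(\Sigma)$ be the finite-index subgroup preserving every $E_i$. Its translates of $A$ all contain the $E_i$ in the chosen component and miss the others.

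For $g\in\MCG_0(\Sigma)$, each end in $A\triangle gA$ is non-maximal and lies below some $y_i\in A$ and some $y_j\notin A$. Since $E_i$ and $E_j$ are not adjacent, $A\triangle gA$ contains only countably many non-planar ends. By hypothesis, it contains only countably many planar ends. So Theorem~\ref{thm:criterion} applies to a finite-index subgroup of the lattice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Proposition~\ref{prop:universal} gives one direction. For the other, we use the fact that finite subgroups of $\MCG(\Sigma)$ lift to groups of homeomorphisms \cite{ACCL}. If $\Sigma$ has finite genus, such a group acts faithfully on the closed surface of the same genus. This excludes all large alternating groups.

Suppose that $\Sigma$ has infinite genus, that $\mc Q(\Sigma)$ is disconnected, and that $\SL_3(\Q)<\MCG(\Sigma)$. This infinite simple group lies in $\MCG_0(\Sigma)$. The non-maximal planar ends form an invariant open set. Filling them in gives a surface $\Sigma^\flat$ of infinite genus and a homomorphism $\MCG(\Sigma)\to\MCG(\Sigma^\flat)$. By the previous proof, $A\cap E(\Sigma^\flat)$ satisfies the hypotheses of Theorem~\ref{thm:criterion} for $\SL_3(\Z)$. So $\SL_3(\Z)$ has finite image in $\MCG(\Sigma^\flat)$, and by simplicity $\SL_3(\Q)$ has trivial image.

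An involution in $\SL_3(\Q)$ is realized by an involution of $\Sigma$, which extends to $\Sigma^\flat$. The extension is a non-trivial isometry of some complete hyperbolic metric, so it is not isotopic to the identity. This is a contradiction.
\end{proof}

\appendix
\section{An elementary argument for $\SL_n(\Z)$}\label{sec:appendix}

Let $\Gamma$ have finite index in $\SL_n(\Z)$ with $n\ge3$. For these groups, (L2) is a theorem of Witte \cite{Wit}. We prove Theorem~\ref{thm:fixed} for them without harmonic maps. The strategy of combining distortion with bounded generation is that of Shalom and Willis \cite{SW}. In place of their scale function we use a Harder--Narasimhan type filtration.

\begin{lem}\label{lem:gap}
If $g$ acts on a commensurate family $\mc L$ and $d(V,g^mV)<m$ for some $V\in\mc L$ and $m\ge1$, then $g$ has a fixed point.
\end{lem}

\begin{proof}
For $\mathbf V=(V_1,\dots,V_m)\in\mc L^m$ and $0\le t\le m$, put
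\[
\Phi_{\mathbf V,t}(W)=\sum_i\rk(W\cap V_i)-t\rk W .
\]
Replacing $W$ by $(W+\bigcap V_i)\cap\sum V_i$ does not decrease this function. So its maximum $\phi(t)$ is the maximum of finitely many affine functions of $t$ with integer coefficients. We have $\phi(0)=\sum\rk V_i$ and $\phi(m)=0$. For irrational $t$, every maximizer has rank $-\phi'(t)$.

Suppose $V_i\subseteq V_i'$ for all $i$. The dimension formula for $W\cap V_i$ and $W'\cap V_i'$ gives
\[
\Phi_{\mathbf V,t}(W\cap W')+\Phi_{\mathbf V',t}(W+W')\ge\Phi_{\mathbf V,t}(W)+\Phi_{\mathbf V',t}(W').
\]
If $W$ and $W'$ are maximizers for $\mathbf V$ and $\mathbf V'$, then $W\cap W'$ is a maximizer for $\mathbf V$. For irrational $t$, this forces $W\subseteq W'$. Thus the maximizer $W_t(\mathbf V)$ is unique. It is symmetric and monotone in the entries of $\mathbf V$, it is equivariant, and $\int_0^m\rk W_t(\mathbf V)\,dt=\sum\rk V_i$.

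Take $\mathbf V=(V,gV,\dots,g^{m-1}V)$. Obtain $\mathbf V_-$ and $\mathbf V_+$ by replacing the first entry with $V\cap g^mV$ and $V+g^mV$. Both $W_t(\mathbf V)$ and $gW_t(\mathbf V)$ lie between $W_t(\mathbf V_-)$ and $W_t(\mathbf V_+)$. Moreover,
\[
\int_0^m\left(\rk W_t(\mathbf V_+)-\rk W_t(\mathbf V_-)\right)dt=d(V,g^mV)<m .
\]
The integrand is a non-negative integer, so it vanishes for some irrational $t$. For this $t$, the space $W_t(\mathbf V)$ is fixed by $g$.
\end{proof}

Every element of $\SL_n(\Z)$ is a product of boundedly many powers of the elementary matrices $e_{ij}$ \cite{CK}. Let $N$ be the index of a finite-index normal subgroup contained in $\Gamma$. Dividing exponents by $N$ with remainder, we write each element of $\Gamma$ as a product of boundedly many powers of elements from a fixed finite set of conjugates of the $e_{ij}^N$, times an element of a fixed finite subset of $\Gamma$. For each of these conjugates $g$, the word length of $g^m$ in $\Gamma$ is $o(m)$. By Lemma~\ref{lem:gap}, $g$ has bounded orbits in any action of $\Gamma$ on a commensurate family. Hence so does $\Gamma$, and Lemma~\ref{lem:bounded} gives a fixed point.

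\end{document}
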